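\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\dd}{\partial}
\newcommand{\EE}{\mathcal E}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sm}{\smallsetminus}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{que}[lem]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\begin{document}
\title{Tropical-to-Lagrangian correspondence in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The paper determines which weighted polyhedral complexes in the moment polyhedron of a smooth toric variety lift to embedded Lagrangian submanifolds. In every dimension and codimension the answer is the balancing condition taken modulo 2. In particular, every tropical variety in $\R^n$ has such a lift.

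For $n\ge3$ we also determine when the lift can be graded. This is possible for all smooth tropical varieties and for all tropical varieties of dimension at most five, while a six-dimensional example has no orientable lift. Spin lifts are related to real phase structures, and the Bergman fans of the Fano and MacLane matroids have none. These examples disprove a conjecture of Hicks.
\end{abstract}
\maketitle

\section{Background material}
\subsection{Toric varieties and conormal tori}
Let $n\ge2$ and $\Theta=\R^n/\Z^n$. We identify $\R^n\times\Theta$, with the form $\omega=\sum dx_j\wedge dy_j$, and $(\C^\times)^n$. All polyhedra are convex and have rational slopes. For a polyhedron $\tau\subset\R^n$ we write $\tau^\circ$ for its relative interior, $N_\tau\subset\Z^n$ for the lattice of vectors parallel to it, and $\Theta_\tau\subset\Theta$ for the subtorus orthogonal to it. Thus $H^1(\Theta_\tau)=\Z^n/N_\tau$, and $\tau\times(y+\Theta_\tau)$ is Lagrangian for every $y\in\Theta$.

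Let $\Delta\subset\R^n$ be a \emph{Delzant domain}: an $n$-dimensional polyhedron in which the primitive normals $p_i$ of the facets through any point form part of a basis of $\Z^n$. It defines a symplectic toric manifold $M_\Delta$ with moment map $\mu:M_\Delta\to\Delta$. Topologically $M_\Delta$ is the quotient of $\Delta\times\Theta$ whose fiber over an open face $F^\circ$ is $\Theta/\Theta_F$. The case $\Delta=\R^n$ is allowed.

\subsection{Weighted complexes in $\Delta$}
A \emph{weighted complex} in $\Delta$ is a finite polyhedral complex $V\subset\Delta$ of pure dimension $k\ge1$ whose facets $\sigma$ meet $\Int\Delta$ and carry positive integer weights $w(\sigma)$. Faces of dimension $k-1$ are \emph{ridges}. Their union is denoted by $S$, and its open $\epsilon$-neighborhood in $\R^n$ by $U_\epsilon$. For a ridge $\tau$ and a facet $\sigma\supset\tau$ let $u_\sigma$ be the generator of $N_\sigma/N_\tau$ pointing into $\sigma$. Put
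\[
b(\tau)=\sum_{\sigma\supset\tau}w(\sigma)u_\sigma\in\Z^n/N_\tau .
\]

\begin{defn}
The complex $V$ is \emph{even} if the following holds for each ridge $\tau$.
\begin{enumerate}
\item If $\tau^\circ\subset\Int\Delta$, then $b(\tau)$ is divisible by 2.
\item If $\tau^\circ$ lies in an open facet of $\Delta$ with primitive normal $p$, then $\langle p,b(\tau)\rangle$ is even.
\end{enumerate}
Nothing is required of ridges in faces of $\Delta$ of codimension at least 2.
\end{defn}

\begin{lem}\label{even}
$V$ is even if and only if $\sum_{\sigma\supset\tau}w(\sigma)[\Theta_\sigma]$ vanishes in $H_{n-k}(\mu^{-1}(x);\F)$ for every ridge $\tau$ and $x\in\tau^\circ$.
\end{lem}
\begin{proof}
Let $x\in F^\circ$ for a face $F\subset\Delta$ of codimension $c$. The sum lies in the homology of $\Theta_\tau/\Theta_F$, a retract of $\mu^{-1}(x)$ of dimension $n-k+1-c$. For $c=0$ it is Poincar\'e dual to $b(\tau)$. For $c=1$ the map $\Theta_\sigma\to\Theta_\tau/\Theta_F$ has degree $\pm\langle p,u_\sigma\rangle$. For $c\ge2$ the homology group is zero.
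\end{proof}

Let $Q$ be a large cube centered at the origin. By Hardt's semialgebraic triviality theorem, $V\sm\Int Q$ is homeomorphic to $(V\cap\dd Q)\times[0,\infty)$, compatibly with the faces. So $V$, $S$ and their preimages under $\mu$ are compact polyhedra with a collar attached. For such spaces, locally finite homology $H^{lf}_*$ and bordism of proper maps agree with the relative theories of the compact part and its boundary: one cuts along a regular level of the collar coordinate and pushes the remainder to infinity.

\subsection{Tropical varieties in $\R^n$}
A \emph{tropical variety} is a weighted complex in $\R^n$ with $b(\tau)=0$ for all ridges. It is \emph{smooth} if its weights are 1 and it is locally isomorphic, over $\Z$, to Bergman fans of matroids. In that case any proper subset of the vectors $u_\sigma$ at a ridge is part of a basis of $\Z^n/N_\tau$.

The open faces make $V^+=V\cup\{\infty\}\subset S^n$ a based cell complex. Orient a facet $\sigma$. For $I\subset\{1,\dots,n\}$ with $|I|=k$ let $\det_I(\sigma)$ be the $I$-th minor of a positive basis of $N_\sigma$. Orient $\Theta_\sigma$ so that $T\sigma\oplus T\Theta_\sigma=\R^n$ is positive. The resulting orientation of $\sigma\times\Theta_\sigma$ is independent of the choice and is called \emph{standard}. We have
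\begin{equation}\label{star}
[\Theta_\sigma]=\sum_I\pm\det\nolimits_I(\sigma)\,e_{I^c}\in\textstyle\bigwedge^{n-k}\Z^n=H_{n-k}(\Theta),
\end{equation}
with signs depending only on $I$. Balancing gives cycles
\[
[V]_I=\sum_\sigma w(\sigma)\det\nolimits_I(\sigma)[\sigma]\in\tilde H_k(V^+).
\]
A homology class is \emph{spherical away from 2} if its product with some power of 2 lies in the image of the stable Hurewicz map $\pi^s_*\to\tilde H_*$.

\begin{defn}[\cite{RRS}]
Let all weights be 1. A \emph{real phase structure} assigns to each facet a coset $\EE(\sigma)$ of $N_\sigma\otimes\F$ in $\F^n$ so that, for every ridge $\tau$, each point of $\F^n$ lies in an even number of the $\EE(\sigma)$ with $\sigma\supset\tau$.
\end{defn}

\section{Main results}
\begin{defn}\label{lift}
An \emph{$\epsilon$-lift} of $V$ is a proper Lagrangian immersion $\nu:L\to M_\Delta$ of a manifold without boundary with two properties.
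\begin{itemize}
\item[(i)] $\mu(\nu(L))\subset V\cup U_\epsilon$.
\item[(ii)] Each point of $\sigma\sm\overline{U_\epsilon}$ has a neighborhood $O\subset\sigma$ over which $L$ is a disjoint union of $w(\sigma)$ \emph{sheets}. A sheet is mapped diffeomorphically onto $\{(x,y)\mid x\in O,\ y\in s(x)+\Theta_\sigma\}$ for a smooth map $s:O\to\Theta$.
\end{itemize}
A sheet is \emph{flat} if $s$ is constant.
\end{defn}

\begin{theorem}\label{T1}
For a weighted complex $V$ in a Delzant domain the following are equivalent.
\begin{itemize}
\item[(a)] $V$ is even.
\item[(b)] For every $\epsilon>0$ there is an embedded $\epsilon$-lift with flat sheets.
\item[(c)] There are $\epsilon$-lifts for arbitrarily small $\epsilon$.
\end{itemize}
In particular, every tropical variety in $\R^n$ has embedded lifts.
\end{theorem}

\begin{rmk}
Mikhalkin \cite[Theorem 1]{Mi} constructed immersed lifts of even primitive tropical curves, and such curves are even in our sense. Theorem \ref{T1} removes the restrictions on dimension, valence and weights, gives the weakest possible boundary conditions, and produces embeddings.

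Earlier constructions concern curves and hypersurfaces. Matessi \cite{Mat} treated smooth hypersurfaces in $\R^2$ and $\R^3$, and Hicks \cite{Hi1} hypersurfaces in $\R^n$. Mak and Ruddat \cite{MR} treated curves in mirror quintics, and Haney \cite{Ha} four-valent vertices. Sheridan and Smith \cite[Theorem 4.11]{SS} found immersed graded lifts of all tropical 1-cycles.
\end{rmk}

Let $\Omega=\bigwedge_j(dx_j+i\,dy_j)$. A \emph{grading} of a Lagrangian in $(\C^\times)^n$ or $\C^n$ is a continuous real function $\theta$ on it such that $e^{-i\theta}\Omega$ restricts to a real volume form. A grading exists exactly when the Maslov class vanishes, and it determines an orientation. On a flat sheet the constant $(n-k)\pi/2$ is a grading, and it gives the standard orientation.

\begin{theorem}\label{T2}
For a tropical variety $V\subset\R^n$, $n\ge3$, the following are equivalent.
\begin{itemize}
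\item[(a)] All classes $[V]_I$ are spherical away from 2.
\item[(b)] For every $\epsilon>0$ there is an embedded $\epsilon$-lift with flat sheets and a grading equal to $(n-k)\pi/2$ on all of them.
\item[(c)] For arbitrarily small $\epsilon$ there is an $\epsilon$-lift with an orientation that is standard on all sheets.
\end{itemize}
\end{theorem}

In Section \ref{examples} we show that these conditions hold for all smooth $V$ and whenever $k\le5$, and that they can fail for every $k\ge6$.

\begin{theorem}\label{T3}
Let $V\subset\R^n$, $n\ge3$, be a smooth tropical variety. If $V$ has a real phase structure, then the lifts in Theorem \ref{T2}(b) can be chosen to be spin. Conversely, if every ridge lies in at most seven facets and $V$ has spin $\epsilon$-lifts for arbitrarily small $\epsilon$, then $V$ has a real phase structure.
\end{theorem}

\begin{rmk}
Hicks \cite[Section 1.1]{Hi2} conjectured that every tropical variety in $\R^n$ has geometric Lagrangian lifts. For varieties of weight one these are, among other requirements, graded and spin lifts in the above sense. Propositions \ref{six} and \ref{fano} give counterexamples, the second one with smooth surfaces.

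Our existence results leave some things open. They do not control the topology of the lift over $U_\epsilon$, and for unbounded $V$ of dimension at least 2 the embedded lifts may have infinite topological type. We do not claim that the lifts are exact, admissible at infinity or unobstructed. Dependence on $\epsilon$ is discussed in Remark \ref{family}.
\end{rmk}

We first prove the necessity statements. The constructions occupy Sections \ref{proof1} and \ref{graded}.

Take a ridge $\tau$, a point $x\in\tau^\circ$, a small closed ball centered at $x$, and an $\epsilon$-lift with $\epsilon$ much smaller than the radius. Compose $\mu\nu$ with the orthogonal projection to the span of $\tau$ and choose a regular value near $x$. The part of its preimage lying over the ball is a compact $(n-k+1)$-manifold $L_\tau\subset L$ with framed normal bundle. Its boundary consists of $w(\sigma)$ cosets of $\Theta_\sigma$ for each $\sigma\supset\tau$. The preimage of the ball in $M_\Delta$ retracts onto $\mu^{-1}(x)$, so Lemma \ref{even} gives (c)$\Rightarrow$(a) in Theorem \ref{T1}.

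The next lemma gives (c)$\Rightarrow$(a) in Theorem \ref{T2}.

\begin{lem}\label{orient}
Let $V\subset\R^n$ be a tropical variety, and fix points $x_\sigma\in\sigma^\circ$. Let $L$ be an oriented $\epsilon$-lift with $\epsilon$ small, and let $w'(\sigma)$ count its sheets over $x_\sigma$ with signs. Then $\sum w'(\sigma)\det_I(\sigma)[\sigma]$ is a cycle, and it is spherical away from 2.
\end{lem}
\begin{proof}
Retract a neighborhood of $V^+$ in $S^n$ onto $V^+$, by orthogonal projection near the points $x_\sigma$. Then collapse the collar at infinity, by a map homotopic to the identity which changes nothing over the $x_\sigma$. Call the composition $r$. For small $\epsilon$ the map $r\mu\nu$ is defined on $L$ and is constant outside a compact domain $L_0$, and only the sheets pass over $x_\sigma$.

The bundle $TL\oplus TL\cong TL\otimes\C$ is trivial and $TL$ is oriented. Hence the stable spherical fibration of $TL_0$ has order at most 2, and becomes trivial after inverting 2. By Atiyah duality the fundamental class of $L_0/\dd L_0$ is spherical away from 2. Push it forward by
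\[
L_0/\dd L_0\to V^+\wedge\Theta_+\to V^+\wedge S^{n-k},
\]
where we project $\Theta$ to the coordinates outside $I$ and collapse onto the top cell. By \eqref{star} the image is, up to sign, the suspension of the stated chain.
\end{proof}

The last lemma of this section gives the converse in Theorem \ref{T3}.

\begin{lem}\label{spin}
Let $V\subset\R^n$ be a tropical variety of weight one in which every ridge lies in at most seven facets. For small $\epsilon$, a spin $\epsilon$-lift determines a real phase structure.
\end{lem}
\begin{proof}
The sheet over $\sigma$ induces a spin structure on $\Theta_\sigma$. For small $\epsilon$ it is the same over all points of a prescribed compact convex subset of $\sigma^\circ$. Its difference from the translation invariant, or \emph{Lie}, structure lies in $H^1(\Theta_\sigma;\F)=\F^n/(N_\sigma\otimes\F)$. This difference is the coset $\EE(\sigma)$.

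Fix a ridge $\tau$. For $\sigma\supset\tau$ the coset $\EE(\sigma)$ projects to a two-point set $\ell_\sigma\subset H^1(\Theta_\tau;\F)$. Let $\chi$ be the set of points lying in an odd number of the $\ell_\sigma$. We must show that $\chi$ is empty.

We claim that every affine subspace of codimension $d\le3$ contains an even number of points of $\chi$. This is clear for $d=0$. Twisting the spin structure of $L$ by a class from $H^1(\Theta;\F)$ translates all $\ell_\sigma$, so we may assume that the subspace is linear. It is then the kernel of the restriction $\pi$ to some $d$-dimensional subtorus $\Theta'\subset\Theta_\tau$. Choose a homomorphism retracting $\Theta$ onto $\Theta_\tau$, and take a regular fiber of
\[
L_\tau\to\Theta\to\Theta_\tau\to\Theta_\tau/\Theta' .
\]
This is a compact spin $d$-manifold. The part of its boundary over $\sigma$ consists of $m$ parallel $(d-1)$-tori with the same spin structure. Here $m$ is the divisibility of $u_\sigma|_{\Theta'}$, with $m=0$ if this class vanishes.

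A spin torus of dimension $j\le2$ is nonzero in $\Omega^{spin}_j\otimes\F=\F$ exactly when its structure is the Lie one. So $\sigma$ contributes 1 exactly when $m$ is odd and $0\in\pi(\ell_\sigma)$, that is, when just one point of $\ell_\sigma$ lies in $\ker\pi$. The contributions add up to zero, which proves the claim.

If $\chi$ is nonempty, it has at most 14 points. Split it by a hyperplane into two nonempty parts, keep the smaller one, and repeat. After at most three steps one point is left, contrary to the claim.
\end{proof}

\section{Examples}\label{examples}
\subsection{Varieties with graded lifts}
\begin{prop}\label{good}
Condition (a) of Theorem \ref{T2} holds in each of the following cases:
\begin{enumerate}
\item $k\le5$;
\item $n-k\le2$;
\item $V$ is smooth;
\item $V$ is the tropical fan of an irreducible subvariety $W\subset(\C^\times)^n$.
\end{enumerate}
\end{prop}
\begin{proof}
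(1) Among the groups $\pi^s_q[\frac12]$ with $1\le q\le5$, only $\pi^s_3[\frac12]=\Z/3$ is nonzero. So the only possible Atiyah--Hirzebruch differential on $\tilde H_k(V^+)[\frac12]$ is dual to the Steenrod operation $P^1:\tilde H^{k-4}\to\tilde H^k$ modulo 3. This operation vanishes in degrees at most 1.

(2) The case $k=n$ is trivial. Otherwise Spanier--Whitehead duality identifies the Hurewicz map with the map from stable cohomotopy to cohomology of $S^n\sm V^+$, in degree $n-k-1$. This map is onto in degrees 0 and 1.

(3) Adiprasito and Bj\"orner \cite{AB} proved the following. If $V$ is smooth and a polyhedral complex $H$ divides $\R^n$ into polyhedra containing no lines, then $V$ is obtained from $V\cap H$, up to homotopy, by attaching $k$-cells. Let $H$ consist of the hyperplanes bounding $Q$. Then $\tilde H_j(V^+)=H_j(V\cap Q,V\cap\dd Q)$ is a summand of $H_j(V,V\cap H)$, so
\begin{equation}\label{AB}
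\tilde H_j(V^+)=0\quad\text{for }j<k .
\end{equation}
Now apply the stable Hurewicz theorem.

(4) Choose a proper subvariety $Z\subset W$ with smooth parallelizable complement. Let $g:W\to S^k$ be the projection to the torus with coordinates $y_i$, $i\in I$, followed by a map of degree one. Being affine, $Z$ has the homotopy type of a complex of dimension less than $k$. So $g$ can be deformed to be constant near $Z$. A regular fiber is then a stably framed $k$-manifold, closed in $W$.

The amoeba $\mu(W)$ lies within bounded distance of $V$. For small $t>0$ the map $r\circ t\mu$, with $r$ as in Lemma \ref{orient}, therefore turns this fiber into an element of $\pi^s_k(V^+)$. Its coefficient at $\sigma$ is the degree of $g$ on the $k$-cycle cut out of $W$ by the preimage of a small disk normal to $\sigma$ at a generic point $x_\sigma$. As $t\to0$ this cycle, translated by $-x_\sigma/t$, tends to the corresponding slice of the initial degeneration of $W$. That degeneration consists of $w(\sigma)$ cosets of $N_\sigma\otimes\C^\times$, counted with multiplicity \cite[\S3.4]{MS}. So the degree is $w(\sigma)\det_I(\sigma)$, up to a sign independent of $\sigma$.
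\end{proof}

\subsection{Example: a variety without orientable lifts}
The obstruction used here is the one found by Thom \cite{Th} for representing cycles by manifolds.

\begin{prop}\label{six}
For every $k\ge6$ there is a $k$-dimensional tropical variety in some $\R^n$, with all weights 1, which has no orientable $\epsilon$-lift for small $\epsilon$.
\end{prop}
\begin{proof}
We first build a compact 6-cycle with weights $\pm1$. Take the barycentric subdivision of a triangulation of $\cp^3$. Its vertices have colors $0,\dots,6$, and each 6-simplex $s$ has one vertex of each color. Let $e(s)=\pm1$ compare the order of colors with the orientation. Adjacent 6-simplices have opposite signs. Fix $s_0$ with $e(s_0)=1$.

To a vertex $v$ of $s_0$ attach the set $P_v=\{0\}$, with $\sgn(0)=1$. To any other vertex attach $P_v=\{a_v,b_v,a_v+b_v\}\subset\Z$, with signs $1,1,-1$ respectively. Choose all the latter integers nonzero and distinct. For every $v$ we have
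\begin{equation}\label{par}
\sum_{t\in P_v}\sgn(t)\,(1,t)=(1,0).
\end{equation}
Let $p(i,t)\in(\R^2)^7$ have $i$-th component $(1,t)$ and the other components zero. Write $x_i$ for the first coordinate of the $i$-th factor. All these points lie in the hyperplane $H=\{\sum x_i=1\}$.

For each 6-simplex $s=(v_0,\dots,v_6)$ and each choice of $t_i\in P_{v_i}$, take the simplex with vertices $p(i,t_i)$ and give it the weight $e(s)\prod\sgn(t_i)$. These simplices are unimodular, with barycentric coordinates $x_i$. They form an embedded simplicial complex $K\subset H$, since the seven factors are independent.

This complex is balanced. Indeed, a ridge missing the color $i$ lies over a 5-simplex shared by two 6-simplices of opposite signs, and by \eqref{par} their contributions cancel. Sending $p(i,t)$ to the vertex $v$ of color $i$ with $t\in P_v$ defines a simplicial map $g:K\to\cp^3$. The preimage of $s_0^\circ$ is a single open simplex $\sigma_0^\circ$, of weight 1.

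Next we remove the negative weights. Let $\Gamma\subset\R^2$ be the tropical line with rays $(1,0)$, $(0,1)$, $(-1,-1)$. For each simplex $\sigma$ of weight $-1$ add seven new coordinates $h_0,\dots,h_6$ to the ambient space. In the product of the affine span of $\sigma$ with this copy of $\R^7$ put
\[
T_\sigma=\{(x_i,h_i)\in\Gamma\text{ for all }i\}.
\]
This is the transverse intersection of $\Gamma^7$ with $\sum x_i=1$, so it is a tropical variety. Its weights are 1, because $x_i$ takes the values $0,\pm1$ on the ray generators. Its intersection with $\{h=0\}$ is exactly the facet $\sigma$. Thus in $V=K+\sum T_\sigma$ the negative simplices cancel, and $V$ is a tropical variety with all weights 1.

Each map $g|_\sigma$ is null-homotopic in the connected space $\cp^3\sm s_0^\circ$. So it extends to a based map of $T_\sigma^+$ into that space. We obtain $g:V^+\to\cp^3$ with $g^{-1}(s_0^\circ)=\sigma_0^\circ$.

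Suppose $L$ is an orientable $\epsilon$-lift with $\epsilon$ small, and orient it in any way. Apply Lemma \ref{orient} to the coordinates $x_1,\dots,x_6$. The resulting cycle has coefficient $\pm1$ at $\sigma_0$, so $g$ maps it to $\pm[\cp^3]$. Hence $[\cp^3]$ is spherical away from 2. But $P^1\xi=\xi^3$ for the generator $\xi\in H^2(\cp^3;\Z/3)$, and the image of $P^1$ vanishes on stably spherical classes. This is a contradiction.

For $k>6$ use $V\times\R^{k-6}$ and the suspension of $g$.
\end{proof}

\subsection{Example: Bergman fans}
Real phase structures on the Bergman fan of a matroid correspond bijectively to orientations of the matroid \cite[Theorem 1.1]{RRS}. For a matroid of rank 3 on at most eight elements, each ray of the fan lies in at most seven facets. By Theorem \ref{T3}, such a fan has spin lifts if and only if the matroid is orientable. The Fano and MacLane matroids have seven and eight elements and are not orientable \cite[\S6.6]{OM}. Hence we have the following.

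\begin{prop}\label{fano}
The Bergman fans of the Fano matroid in $\R^6$ and of the MacLane matroid in $\R^7$ have embedded graded lifts. For small $\epsilon$ they have no spin $\epsilon$-lift, even an immersed one.
\end{prop}

The MacLane matroid is representable over $\C$. So even the tropicalization of a complex plane need not have a spin lift.

\section{Proof of Theorem \ref{T1}}\label{proof1}
It remains to prove (a)$\Rightarrow$(b). We place flat sheets over the facets and show that their boundary bounds near $\mu^{-1}(S)$. The reduction of Lagrangian bordism to Thom spectra is due to Eliashberg \cite{El}, and was developed by Audin \cite{Au} and, for non-exact forms, by Rathel-Fournier \cite{RF}. The module structure used below appears in \cite{Ki}.

We use the relative $C^0$-dense form of the Gromov--Lees theorem.

\begin{thm}[{\cite{Le}, \cite[\S3.4.2]{Gr}, \cite[Ch.~16]{EMi}}]\label{GL}
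Let $f:L^n\to(M^{2n},\omega)$ be a map covered by a complex isomorphism $\phi:TL\otimes\C\to f^*TM$. Suppose that near a closed codimension zero submanifold $A\subset L$ the pair $(f,\phi)$ comes from a Lagrangian immersion, and that $f^*[\omega]=0$ in $H^2(L,A;\R)$. Then $(f,\phi)$ is homotopic relative to $A$ to a Lagrangian immersion which is arbitrarily $C^0$-close to $f$.
\end{thm}

(This form follows from the $h$-principle for Legendrian immersions. Make $f$ a smooth immersion, and write the pull-back of $\omega$ to a thin normal disk bundle as $d\beta$ with $\beta|_A=0$. Then work in the product of that bundle with $\R$, with contact form $dz-\beta$.)

\subsection{The sheets}
Fix $\epsilon$. Write a facet $\sigma$ as $\{l_i\ge0\}$ in its affine span, and put
\[
D_\sigma=\{x\in\sigma^\circ\mid \textstyle\sum_i1/l_i(x)\le c\}.
\]
For large $c$ this is a closed convex domain with smooth boundary, and $\sigma\sm\Int D_\sigma\subset U_{\epsilon/2}$. Each outward normal ray of $D_\sigma$ meets $\dd\sigma$ once, at bounded distance. This identifies $\dd D_\sigma$ with $\dd\sigma$.

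For every $\sigma$ choose $w(\sigma)$ distinct cosets $y+\Theta_\sigma$, and let $A$ be the union of the sets $D_\sigma\times(y+\Theta_\sigma)$. It is a properly embedded Lagrangian with boundary. Motion along the normal rays is a proper homotopy over $U_{\epsilon/2}$, which we call the \emph{collar}. It joins the inclusion of $\dd A$ to a map
\[
f_\dd:\dd A\to Y=\mu^{-1}(S).
\]
Suppose that $\dd A=\dd P$ and that $f_\dd$ extends to a proper map $P\to Y$. Gluing $A$, the collar and $P$ gives a proper map $f:L\to M_\Delta$.

\begin{lem}\label{hp}
Suppose that the isomorphism $TA\otimes\C\cong TM_\Delta|_A$ extends to a stable isomorphism $\phi$ over $L$, and that $f^*[\omega]=0$ in $H^2(L,A;\R)$. Then there is an $\epsilon$-lift $\nu:L\to M_\Delta$ with flat sheets whose differential is stably homotopic to $\phi$, relative to the sheets. Its only multiple points are transverse double points over $U_\epsilon$, and they form a closed discrete set.
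\end{lem}
\begin{proof}
The space $U/U(n)$ is $2n$-connected, so $\phi$ destabilizes relative to $A$. Apply Theorem \ref{GL}, moving $\mu f$ by less than $\epsilon/2$. The result is proper and maps $L\sm A$ over $U_\epsilon$, so it is an $\epsilon$-lift. Since $A$ is embedded, all multiple points lie over $U_\epsilon$. A generic Lagrangian perturbation there finishes the proof.
\end{proof}

Polterovich surgery \cite{Po} removes a transverse double point inside an arbitrarily small ball. So it suffices to find $P$ satisfying the hypotheses of Lemma \ref{hp}.

\subsection{Reduction to homology}
The space $U/O$ classifies stable real bundles with trivialized complexification. Let $\mathbf E$ be the Thom spectrum of $U/O\to BO$, and let $\mathbf E_0$ be that of the universal cover of $U/O$.

Consider the double loop map $\Omega^2S^3\to BO$ extending the generator of $\pi_1BO$. By Mahowald's theorems \cite{Mah,CMT}, its Thom spectrum is $H\F$, and the Thom spectrum of its restriction to the universal cover is 2-locally $H\Z$. Now $U/O\to BO$ is an infinite loop map which is onto on $\pi_1$, and $\Omega^2S^3$ is the free double loop space on $S^1$. So Mahowald's map factors through $U/O$. We obtain maps preserving the units,
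\begin{equation}\label{units}
H\F\to\mathbf E,\qquad H\Z_{(2)}\to(\mathbf E_0)_{(2)}.
\end{equation}

Represent $[\omega]\in H^2(M_\Delta,A;\R)$ by a map $M_\Delta\to K(\R,2)$ sending $A$ to the base point, where $\R$ is discrete. A \emph{formal structure} on a map $f:P\to M_\Delta$ consists of a stable isomorphism $TP\otimes\C\cong f^*TM_\Delta$ and a null-homotopy of the composition $P\to K(\R,2)$. The manifold $A$ has a tautological formal structure, which the collar transports to $f_\dd$. A proper null-bordism of $f_\dd$ in $Y$ with a formal structure gives both hypotheses of Lemma \ref{hp}.

\begin{lem}\label{bord}
Such a null-bordism exists if $(f_\dd)_*[\dd A]$ vanishes in $H^{lf}_{n-1}(Y;\F)$.
\end{lem}
\begin{proof}
Formal structures are lifts of $f$ to a fibration $\mathcal B\to Y$ with fiber $U/O\times K(\R,1)$, together with an identification of the stable normal bundle with the one given by $\mathcal B\to BO$. By the Pontryagin--Thom theorem the bordism group is $\pi_{n-1}\mathbf T$. Here $\mathbf T$ is the Thom spectrum of $\mathcal B$ over the compact part of $Y$, relative to its boundary.

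Whitney sum makes $U/O$ act on $\mathcal B$, so there is a unital action $\mathbf E\wedge\mathbf T\to\mathbf T$. By \eqref{units} the composition
\[
\mathbf T\to H\F\wedge\mathbf T\to\mathbf E\wedge\mathbf T\to\mathbf T
\]
is the identity. Thus the mod 2 Hurewicz map of $\mathbf T$ is injective, and it is enough to check that all characteristic numbers of $\dd A$ vanish.

The space $K(\R,1)$ is $\F$-acyclic, and $H^*(U/O;\F)$ is generated by Stiefel--Whitney classes. By the Leray--Hirsch theorem the characteristic numbers are spanned by the numbers $\langle m\cdot f_\dd^*a,[\dd A]\rangle$, where $a\in H^*_c(Y;\F)$ and $m$ is a monomial in Stiefel--Whitney classes. The manifold $\dd A$ is stably parallelizable, so only $m=1$ matters. These numbers vanish by assumption.
\end{proof}

\subsection{The homology class}
\begin{lem}\label{hom}
If $V$ is even, then $(f_\dd)_*[\dd A]=0$ in $H^{lf}_{n-1}(Y;\F)$.
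\end{lem}
\begin{proof}
The class in question is the boundary of the class of the sheets in $H^{lf}_n(\mu^{-1}(V)\sm Y;\F)$. We show that the latter extends to $\mu^{-1}(V)$. For $\Delta=\R^n$ this is the K\"unneth formula. In general we use a Koszul complex, as in \cite{Fr}.

For a face $\tau$ of $V$ let $J(\tau)$ be the set of facets of $\Delta$ containing it, and let $G_\tau=\Z^n/\langle p_i\mid i\in J(\tau)\rangle$. The fiber of $\mu$ over $\tau^\circ$ is the classifying space of $G_\tau$, naturally in $\tau$. So the locally finite homology of $\mu^{-1}(V)$ is computed by the total complex $\bigoplus_\tau[\tau]\otimes\bar C(G_\tau)$, where $\bar C$ is the normalized bar complex. For an abelian group, $\bar C$ is a strictly anticommutative differential algebra with divided powers \cite[Ch.~V]{Br}.

Let $K(\tau)$ be the tensor product of $\bigwedge\Z^n$ with the divided power algebra on generators $b_i$, $i\in J(\tau)$, of degree 2, with $db_i=p_i$. These $p_i$ are part of a basis, so $K(\tau)\to\bigwedge G_\tau$ is a quasi-isomorphism. Write $p_i=\sum_jp_{ij}e_j$, and choose once and for all $\beta_i\in\bar C_2(\Z^n)$ with
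\[
d\beta_i=\textstyle\sum_jp_{ij}[e_j]-[p_i].
\]
For $i\in J(\tau)$ the element $[p_i]$ is zero in $\bar C(G_\tau)$. Therefore $e_j\mapsto[e_j]$, $b_i\mapsto\beta_i$ defines a map $K(\tau)\to\bar C(G_\tau)$ of differential algebras with divided powers. It is an isomorphism on $H_1$, and both homologies are exterior algebras on $H_1$. So it is a quasi-isomorphism.

Both maps are natural in $\tau$, and all complexes are free over $\Z$. Hence we may compute with $\bigoplus_\tau[\tau]\otimes\bigwedge G_\tau\otimes\F$ instead, compatibly with the filtration by skeleta. In this complex $\sum w(\sigma)[\sigma]\otimes[\Theta_\sigma]$ is a cycle by Lemma \ref{even}. It is the required extension.
\end{proof}

Lemmas \ref{hp}, \ref{bord} and \ref{hom} prove Theorem \ref{T1}.

\begin{rmk}\label{family}
The definition in \cite{Mi} asks for a smooth family in $\epsilon$. For curves we obtain one, of embedded lifts of fixed finite type. Indeed, the dilation of a small ball centered at a vertex lifts to a conformally symplectic map of its preimage which preserves flat sheets. The same applies to fans in $\R^n$. For a general $V$ we do not claim that the embedded lifts for different $\epsilon$ are isotopic.
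\end{rmk}

\section{More background material: graded surgery and Lagrangian caps}
Let $P,P'\subset\C^m$ be transverse graded Lagrangian planes. In suitable unitary coordinates $P'=\operatorname{diag}(e^{i\phi_j})P$ with $0<\phi_j<\pi$. Put
\[
\deg(P,P')=\tfrac1\pi\big(\textstyle\sum\phi_j+\theta_P-\theta_{P'}\big)\in\Z .
\]
We use the following standard facts, cf.\ \cite{Se}.
\begin{itemize}
\item $\deg(P,P')+\deg(P',P)=m$, and the parity of the degree determines the sign of the intersection.
\item If $\deg(P,P')=1$, then one of the Polterovich surgeries of $P\cup P'$ carries a grading extending the given ones.
\item Let $z=f_+$ and $z=f_-$ be the upper and lower branches of a front, joined along a cusp edge. At a nondegenerate critical point of $f_+-f_-$, the graphs $P_\pm$ of $df_\pm$ satisfy
\begin{equation}\label{cusp}
\deg(P_-,P_+)=1+\operatorname{ind}(f_+-f_-).
\end{equation}
\end{itemize}

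Pushing the lower branch of a cusp through the upper one over a compact domain is called \emph{stabilization}. In Legendrian dimension at least 2 the result is \emph{loose}, see \cite{Mu} and \cite[Ch.~7]{CE}.

For a self-transverse immersion of a connected oriented $n$-manifold with finitely many double points, the index $I$ counts them with signs if $n$ is even, and modulo 2 if $n$ is odd. We need a special case of a theorem of Eliashberg and Murphy.

\begin{thm}[{\cite[Theorem 2.3]{EM}}]\label{caps}
Let $n\ge3$, and let $f:R\to\C^n\sm\{0\}$ be a proper exact self-transverse Lagrangian immersion of a connected manifold, with finitely many double points and $I(f)=0$. Suppose that near the origin $f$ is the cone over a connected loose Legendrian in $S^{2n-1}$. If $n=3$, suppose also that the complement of the image contains arbitrarily large symplectic balls. Then a compactly supported Hamiltonian regular homotopy takes $f$ to an embedding.
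\end{thm}

\section{Graded and spin lifts}\label{graded}
\subsection{Removing a double point of arbitrary degree}
Surgery preserves a grading only in degrees $1$ and $n-1$. For the other degrees we use the following replacement.

\begin{prop}\label{res}
Let $n\ge3$, and let $P_0,P_1\subset\C^n$ be transverse Lagrangian planes with arbitrary gradings. There is a properly embedded graded spin Lagrangian which agrees with $P_0\cup P_1$, gradings included, outside a compact set.
\end{prop}

After rescaling, this model fits into any Darboux ball around a transverse double point. It is glued along two spheres $S^{n-1}$, which have unique spin structures. So \emph{a graded self-transverse Lagrangian immersion can be made embedded by changes near its double points, keeping the grading, and keeping it spin if it was spin.}

For $n=3$ the next lemma is the construction behind the Maslov zero embedding of $S^1\times S^2$ in \cite{EEMS}.

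\begin{lem}\label{plug}
There are a loose Legendrian sphere $\Lambda\subset S^{2n-1}$, an immersed graded Lagrangian $D\cong\R^n$ in $\C^n$, and an embedded graded spin Lagrangian $F\subset\C^n$, such that outside a compact set $D$ and $F$ are both the cone over $\Lambda$, with the same grading.
\end{lem}
\begin{proof}
Identify $S^{2n-1}$ minus a point with $J^1\R^{n-1}$, and its symplectization with $T^*(\R^{n-1}\times\R_{>0})$. The cone over a front $z=h(q)$ becomes the graph of $d(t\,h(q))$.

Present the standard Legendrian unknot by a front with two branches and one cusp edge, the branches being $z=0$ and $z=1$ over some ball. This unknot is isotopic to $S^{2n-1}\cap\R^n$. So its cone agrees near infinity with an embedded Lagrangian $D_0\cong\R^n$. By rescaling we may assume that the non-conical part of $D_0$ misses the region used below.

Inside the ball take a torus $C=T^{n-3}$ with a tubular neighborhood $C\times\R^2$, and let $u$ be the coordinate in $\R^2$. Let $\varphi(u)\ge0$ be a compactly supported function with a nondegenerate maximum $\varphi(0)=2$ and no other critical points where $\varphi>0$. Let $\rho(t)$ be nondecreasing, zero for $t\le1$, and equal to $t$ for large $t$. We arrange that $\rho'=\frac12$ at exactly one point $t_0$, and that $\rho''(t_0)>0$.

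Replace the lower branch of $D_0$ by the graph of $d(\rho\varphi)$, and call the result $D$. It is simply connected, hence has a grading. For large $t$ it is the cone over a stabilization $\Lambda$ of the unknot.

The self-intersections of $D$ are the critical points of $t-\rho(t)\varphi(u)$. The equations $\rho'\varphi=1$ and $\rho\,d\varphi=0$ force $u=0$ and $t=t_0$. The Hessian there is positive in $u$ and negative in $t$. Thus near its self-intersection $D$ is the product of the zero section $C\subset T^*C$ with two transverse 3-dimensional branches in $T^*\R^3$.

Gradings in a cotangent bundle may be measured against the fibers, so the factor $C$ does not contribute to them. By \eqref{cusp} the two branches have degree 2 in one order, hence degree $3-2=1$ in the other. Perform the graded surgery in $T^*\R^3$ and multiply by $C$. This gives an embedded graded $F$.

Each branch of $D$ projects diffeomorphically onto a contractible domain of the $(q,t)$-space, by a map which is the identity on the factor $C$. So the spin structure of $D$ induces the same structure on both copies of $C$. It therefore extends over the handle $C\times S^2\times[0,1]$.
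\end{proof}

\begin{proof}[Proof of Proposition \ref{res}]
Call a complex trivialization of the complexified tangent bundle, with a continuous choice of the argument of its determinant, a \emph{graded trivialization}. At a point of an oriented manifold, those inducing the given orientation form a connected space. Hence the graded trivializations of $P_0$ and $P_1$ extend stably over the oriented connected sum $P_0\#P_1$. They destabilize as in Lemma \ref{hp}. For the same reason we may deform this structure so that on some ball it agrees with that of a large ball in $D$.

Puncturing that ball gives a sphere $R$ with three punctures. It has a graded trivialization which near the punctures comes from the ends of $P_0$ and $P_1$, and from the cone over $\Lambda$ near the origin. The maps of the three ends extend to a map $R\to\C^n\sm\{0\}$, as the target is $(2n-2)$-connected. Also $H^2_c(R;\R)\cong H_{n-2}(R;\R)=0$. Theorem \ref{GL} gives a graded Lagrangian immersion with these ends, which we make self-transverse. It is exact, since $R$ is simply connected.

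Next we adjust the index by connected sums, as in \cite{EEMS,Yo}. For $b=1,2$ take a tubular neighborhood $S^b\times D^{n-b}\subset\R^n$ and the front
\[
z=\pm h(s)(1-|u|^2)^{3/2},
\]
where $h>0$ is a Morse function on $S^b$ with two critical points. It defines an exact graded immersion $W_b$ of $S^b\times S^{n-b}$. By \eqref{cusp} its two double points have degrees $n+1$ and $n+1-b$.

Place a small copy of $W_b$ so that it meets $R$ transversally. The algebraic intersection number is zero. Shift the grading of $W_b$ so that one of the intersection points has degree 1, and perform the graded surgery there. The resulting immersion of $R\#W_b$ is graded. It is exact, because its first homology is generated by loops avoiding the neck.

For odd $n$ this operation changes the parity of $I$. For even $n$ let $\eta$ be the sign of a point of odd degree. The operation changes $I$ by $I(W_b)-\eta$, which equals $-\eta$ for $b=1$ and $\eta$ for $b=2$. So after finitely many steps $I=0$, and $R$ is still spin.

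Outside a compact set the image lies in $P_0\cup P_1$, so its complement contains arbitrarily large balls. Theorem \ref{caps} now gives an embedding with the same ends. A compactly supported regular homotopy carries the grading along and does not change it on the ends. Finally, replace the cone near the origin by a small copy of $F$. The gluing is along $S^{n-1}$, so the result is spin.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
The implication (b)$\Rightarrow$(c) is clear, and Lemma \ref{orient} gave (c)$\Rightarrow$(a). Assume (a), and take $A$ as in Section \ref{proof1}.

Put $B=\Theta\times K(\R,1)$ and $G=\pi_1B=\Z^n\oplus\R$, so that $H_*(B)=\bigwedge G$. For a face $\tau$ and $x\in\tau$, the homomorphism $\gamma\mapsto(\gamma,\langle x,\gamma\rangle)$ on $\pi_1\Theta_\tau$ does not depend on $x$. It defines a map $j_\tau:\Theta_\tau\to B$. Up to homotopy these maps are compatible with the inclusions $\Theta_\sigma\subset\Theta_\tau$.

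Map the sheets over $\sigma$ to $B$ by their projection to $\Theta$ and by the second component of $j_\sigma$. This component represents the class of $\lambda=\sum x_jdy_j$ in $H^1(A;\R)$. If it extends to $L$, then $f^*[\omega]=0$ in $H^2(L,A;\R)$, since $\omega=d\lambda$.

Give the sheets translation invariant framings with the standard orientation. They define an element
\[
a\in\pi^s_n\big((V^+/S^+)\wedge B_+\big)=\bigoplus_\sigma\pi^s_{n-k}(B_+).
\]
Its boundary $o\in\pi^s_{n-1}(S^+\wedge B_+)$ is represented by $\dd A$. We claim that $o$ vanishes in $\mathbf E_0$-homology. It suffices to check this after localizing at 2 and after inverting 2. Consider
\[
z=\sum_\sigma w(\sigma)[\sigma]\otimes(j_\sigma)_*[\Theta_\sigma].
\]
Balancing gives a relation among the $[\Theta_\sigma]$ in each $H_{n-k}(\Theta_\tau)$. Applying $j_\tau$ shows that $z$ is a cycle, so $z\in\tilde H_k(V^+)\otimes\bigwedge^{n-k}G$.

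\emph{At the prime 2.} The cycle $z$ extends the Hurewicz image of $a$ to $V^+\wedge B_+$. So $o$ vanishes in integral homology. By \eqref{units} it vanishes in $(\mathbf E_0)_{(2)}$-homology.

\emph{Away from 2.} We have $\pi^s_1(B_+)[\frac12]=G[\frac12]$, and the Pontryagin ring of $B$ is graded commutative. This gives a ring homomorphism
\[
\textstyle\bigwedge G\to\pi^s_*(B_+)[\frac12].
\]
A torus with an invariant framing is a product of framed circles. Hence this homomorphism takes $(j_\sigma)_*[\Theta_\sigma]$ to the framed class of $\Theta_\sigma$, and takes $z$ to $a$.

The group $\bigwedge^{n-k}G$ is the sum of $\bigwedge^{n-k}\Z^n$ and a rational vector space. By \eqref{star} the first component of $z$ is $\sum_I\pm[V]_I\otimes e_{I^c}$. After inverting 2 it comes from $\pi_k^s(V^+)\otimes\bigwedge^{n-k}\Z^n$, by (a). The second component also comes from stable homotopy, since the stable Hurewicz map is a rational isomorphism. So $a$ lifts to $\pi^s_n(V^+\wedge B_+)[\frac12]$, and $o$ vanishes after inverting 2. This proves the claim.

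Thus $\dd A$ bounds a manifold $P$ with a proper map to $S$, a map to $B$, and a stable graded trivialization extending the one given by the framing. On a sheet over $\sigma$ the tautological trivialization differs from the latter by a constant matrix whose determinant has argument $(n-k)\pi/2$. Join this matrix to the identity by a path along which the argument changes by exactly that amount, and insert the path in the collar.

Lemma \ref{hp} now gives a self-transverse $\epsilon$-lift with a grading equal to $(n-k)\pi/2$ on the sheets. Proposition \ref{res} makes it embedded. \qed

\subsection{Proof of Theorem \ref{T3}}
The converse was Lemma \ref{spin}. Let $V$ be smooth, with a real phase structure $\EE$. We repeat the previous construction with other framings.

An integral class $c\in H^1$ of a torus is a map to $SO(2)\subset SO$, and so it twists the invariant stable framing. Since $\pi_1SO=\Z/2$, the result depends only on $c$ modulo 2. Twist the framing of $\Theta_\sigma$ in this way by $\EE(\sigma)\in H^1(\Theta_\sigma;\F)$.

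Fix a ridge $\tau$. Let $u\in H^1(\Theta_\tau)$ be primitive, and let $\ell=\{c,c+u\}\subset H^1(\Theta_\tau;\F)$. Denote by $[u,\ell]\in\pi^s_{n-k}((\Theta_\tau)_+)$ the class of the subtorus $\ker u$, cooriented by $u$, with framing twisted by $c$. We have $[-u,\ell]=-[u,\ell]$. If $u,u'$ are part of a basis and $\ell,\ell',\ell''$ are the sides of a triangle with directions $u,u',u+u'$, then
\begin{equation}\label{tri}
[u,\ell]+[u',\ell']=[u+u',\ell''].
\end{equation}
To see this, split $\Theta_\tau=T^2\times T^{n-k-1}$ so that $u,u'$ is a basis of $H^1(T^2)$. The three twists agree on the second factor, so it suffices to consider three circles in $T^2$. In $\pi^s_1(T^2_+)=H_1(T^2)\oplus\Z/2$ the relation is clear in the first summand. A circle contributes to the second summand exactly when its framing is invariant, that is, when its side contains the origin. This happens for zero or two sides, which proves \eqref{tri}.

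View the sets $\ell_\sigma$, $\sigma\supset\tau$, from Lemma \ref{spin} as the edges of a graph. All its vertices have even valence. By smoothness the only relation modulo 2 among the $u_\sigma$ is their total sum, so the graph is a single polygon. Cut it into triangles by the diagonals from one vertex. Then \eqref{tri} gives $\sum_{\sigma\supset\tau}[u_\sigma,\ell_\sigma]=0$. (For a polygon with two sides this is the relation $[-u,\ell]=-[u,\ell]$.)

Applying the maps $j_\tau$, we see that the new element $a$ is a cellular cycle of $V^+$ with coefficients in $\pi^s_{n-k}(B_+)$. By \eqref{AB} the Atiyah--Hirzebruch spectral sequence for $\pi^s_*(V^+\wedge B_+)$ is concentrated in the column $k$. So $o=0$ already in framed bordism, and $L$ can be taken stably framed, hence spin.

After complexification each twist factors through a loop in $SU(2)$, so it is null-homotopic through maps of determinant one. The graded trivialization is therefore matched with the tautological one on the sheets as before. Lemma \ref{hp} and Proposition \ref{res} finish the proof. \qed

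\begin{que}
Does every tropical variety of codimension 3 satisfy the conditions of Theorem \ref{T2}?
\end{que}

\begin{que}
Is there a non-orientable matroid whose Bergman fan has spin lifts? By Theorem \ref{T3}, some ridge of it would lie in at least eight facets.
\end{que}

\begin{thebibliography}{99}
\bibitem{AB} K. Adiprasito, A. Bj\"orner, \emph{Filtered geometric lattices and Lefschetz section theorems over the tropical semiring}, arXiv:1401.7301.
\bibitem{Au} M. Audin, \emph{Cobordismes d'immersions lagrangiennes et legendriennes}, Hermann, 1987.
\bibitem{OM} A. Bj\"orner, M. Las Vergnas, B. Sturmfels, N. White, G. Ziegler, \emph{Oriented matroids}, 2nd ed., Cambridge University Press, 1999.
\bibitem{Br} K. Brown, \emph{Cohomology of groups}, Springer, 1982.
\bibitem{CE} K. Cieliebak, Y. Eliashberg, \emph{From Stein to Weinstein and back}, AMS, 2012.
\bibitem{CMT} F. Cohen, J. P. May, L. Taylor, \emph{$K(\Z,0)$ and $K(\Z_2,0)$ as Thom spectra}, Illinois J. Math. 25 (1981).
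\bibitem{EEMS} T. Ekholm, Y. Eliashberg, E. Murphy, I. Smith, \emph{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. 23 (2013).
\bibitem{El} Y. Eliashberg, \emph{Cobordisme des solutions de relations diff\'erentielles}, S\'eminaire sud-rhodanien de g\'eom\'etrie I, Hermann, 1984.
\bibitem{EMi} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-principle}, AMS, 2002.
\bibitem{EM} Y. Eliashberg, E. Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. 23 (2013).
\bibitem{Fr} M. Franz, \emph{The integral cohomology of toric manifolds}, Proc. Steklov Inst. Math. 252 (2006).
\bibitem{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem{Ha} S. Haney, \emph{Cusped hyperbolic Lagrangians as mirrors to lines in three-space}, arXiv:2402.03296.
\bibitem{Hi1} J. Hicks, \emph{Tropical Lagrangian hypersurfaces are unobstructed}, J. Topol. 13 (2020).
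\bibitem{Hi2} J. Hicks, \emph{Realizability in tropical geometry and unobstructedness of Lagrangian submanifolds}, Geom. Topol. 29 (2025), 1909--1973.
\bibitem{Ki} N. Kitchloo, \emph{The stable symplectic category and quantization}, arXiv:1204.5720.
\bibitem{Le} J. A. Lees, \emph{On the classification of Lagrange immersions}, Duke Math. J. 43 (1976).
\bibitem{MS} D. Maclagan, B. Sturmfels, \emph{Introduction to tropical geometry}, AMS, 2015.
\bibitem{Mah} M. Mahowald, \emph{Ring spectra which are Thom complexes}, Duke Math. J. 46 (1979).
\bibitem{MR} C. Y. Mak, H. Ruddat, \emph{Tropically constructed Lagrangians in mirror quintic threefolds}, Forum Math. Sigma 8 (2020).
\bibitem{Mat} D. Matessi, \emph{Lagrangian pairs of pants}, arXiv:1802.02993; \emph{Lagrangian submanifolds from tropical hypersurfaces}, arXiv:1804.01469.
\bibitem{Mi} G. Mikhalkin, \emph{Examples of tropical-to-Lagrangian correspondence}, arXiv:1802.06473.
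\bibitem{Mu} E. Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.
\bibitem{Po} L. Polterovich, \emph{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. 1 (1991).
\bibitem{RF} D. Rathel-Fournier, \emph{On cobordism groups of Lagrangian immersions}, arXiv:2409.14651.
\bibitem{RRS} J. Rau, A. Renaudineau, K. Shaw, \emph{Real phase structures on matroid fans and matroid orientations}, J. London Math. Soc. 106 (2022).
\bibitem{Se} P. Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France 128 (2000).
\bibitem{SS} N. Sheridan, I. Smith, \emph{Lagrangian cobordism and tropical curves}, arXiv:1805.07924.
\bibitem{Th} R. Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954).
\bibitem{Yo} T. Yoshiyasu, \emph{On Lagrangian embeddings of closed non-orientable 3-manifolds}, arXiv:1902.05289.
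\end{thebibliography}
\end{document}
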